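\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Sharp quantitative continuity and exact dimensions of spectral measures of quasiperiodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the optimal lower bound on the spectral dimension for bounded $\beta$-almost periodic potentials. For analytic one-frequency operators we prove that, for every irrational frequency, almost every potential and almost every phase, the local spectral and packing dimensions at supercritical energies both equal $\max\{0,1-L(E)/\beta\}$. The formula also holds for every analytic potential at energies of acceleration one, and for the almost Mathieu operator at arithmetically specified phases. For acceleration $\omega$ we obtain the upper bound $\max\{0,1-L(E)/(\omega\beta)\}$ and show that it is attained.
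\end{abstract}

\tableofcontents

\section{Introduction}

Exponentially accurate repetitions of a potential make its spectral measures continuous, while exponential growth of transfer matrices makes them singular. Jitomirskaya and Zhang \cite{JZ} showed that the outcome of this competition is measured by the spectral dimension, and estimated that dimension in terms of the ratio of the two exponential rates. In this paper we compute it.

Let $V$ be a bounded real sequence, and let
\begin{equation}\label{H}
(Hu)(k)=u(k+1)+u(k-1)+V(k)u(k),\qquad u\in\ell^2(\Z).
\end{equation}
Let $\mu=\mu_0+\mu_1$ be the sum of the spectral measures of $\delta_0$ and $\delta_1$, and put $M(z)=\int(x-z)^{-1}d\mu(x)$ and $I(E,\eps)=[E-\eps,E+\eps]$. The local spectral and packing dimensions are
\[
s(E)=\sup\Big\{\gamma\in[0,1]:\liminf_{\eps\downarrow0}\eps^{1-\gamma}|M(E+i\eps)|<\infty\Big\},\qquad
d(E)=\limsup_{\eps\downarrow0}\frac{\log\mu(I(E,\eps))}{\log\eps}.
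\]
Since $\mu(I(E,\eps))\le2\eps\operatorname{Im}M(E+i\eps)$, we have $s(E)\le d(E)$. Also, $d(E)\le1$ for $\mu$-a.e.\ $E$.

As in \cite{JZ}, $V$ is called \emph{$\beta$-almost periodic with parameter $\epsilon>0$} if there are integers $q_n\uparrow\infty$ with
\begin{equation}\label{ap}
|V(j+iq_n)-V(j+(i\pm1)q_n)|\le e^{-\beta q_n},\qquad 1\le j\le q_n,\quad |i|\le e^{\epsilon\beta q_n}/q_n .
\end{equation}
Let $T(l,k)=T(l,k;E)$ be the transfer matrix from site $k$ to site $l$, and set
\[
\Lambda(E)=\lim_{l\to\infty}\frac1l\sup_k\log\|T(k+l,k;E)\|.
\]

Our first result is

\begin{thm}\label{thmC}
Let $V$ be bounded and $\beta$-almost periodic with parameter $\epsilon$. Then for $\mu$-a.e.\ $E$ with $\Lambda(E)<\beta$,
\begin{equation}\label{low}
s(E)\ge\min\Big\{1-\frac{\Lambda(E)}{\beta},\ \frac{\epsilon\beta}{\epsilon\beta+\Lambda(E)}\Big\}.
\end{equation}
Equality occurs in each of the two regimes of the minimum.
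\end{thm}

Theorems 1 and 6 of \cite{JZ} give the lower bound $1-100(1+1/\epsilon)\Lambda/\beta$. Bounds of the same form, with a non-sharp constant, were later obtained for singular Jacobi matrices \cite{HYZ} and unbounded potentials \cite{YZ}. The bound \eqref{low} is positive in the whole range $\Lambda<\beta$, that is, up to the threshold of the sharp Gordon lemma of Avila, You and Zhou \cite{AYZ}.

\subsection{Main application}

Let the potential in \eqref{H} be $V(\theta+k\alpha)$, where $V$ is real analytic on $\T=\R/\Z$ and $\alpha$ is irrational, with convergents $p_n/q_n$. Put
\[
\beta_n=\frac{\log q_{n+1}}{q_n},\qquad \beta=\beta(\alpha)=\limsup_{n}\beta_n .
\]
Let $\Sigma$ be the spectrum, $L(E)$ the Lyapunov exponent, and $\omega(E)$ Avila's acceleration. We call $E$ \emph{supercritical} if $E\in\Sigma$ and $L(E)>0$; then $\omega(E)$ is a positive integer. For such $E$ define
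\[
D_m(E)=\max\Big\{0,\ 1-\frac{L(E)}{m\beta}\Big\},
\]
with $D_m=0$ if $\beta=0$ and $D_m=1$ if $\beta=\infty$.

In this regime the Hausdorff dimension of $\mu$ vanishes, and the following was known about $s$ and $d$.
\begin{itemize}
\item For analytic $V$, $s=1$ if and only if $\beta=\infty$. The upper bound behind this criterion is $s\le(1+c/\beta)^{-1}$, with $c>0$ unspecified \cite{JZ}.
\item For the almost Mathieu operator with $\alpha$-Diophantine phase, Jitomirskaya, Liu and Tcheremchantsev \cite{JLT} proved $d\le2D_1$, and remarked that the factor $2$ may not be sharp. Levi \cite{Le} extended their approach to monotone potentials.
\end{itemize}
To our knowledge the dimension had not been determined for any of these operators with $0<L<\beta<\infty$.

To describe typical potentials, fix any $\rho,c_0>0$ and let $\PP$ be the law of
\begin{equation}\label{W}
W(x)=\sum_{k\ge0}e^{-\rho k}\big(a_k\cos2\pi kx+b_k\sin2\pi kx\big),
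\end{equation}
where the $a_k,b_k$ are independent and uniformly distributed on $[-c_0,c_0]$.

\begin{thm}\label{thmTyp}
Fix any irrational $\alpha$ and any real analytic $V_0$, and let $V=V_0+W$. For $\PP$-a.e.\ $W$, a.e.\ $\theta$, and $\mu$-a.e.\ supercritical $E$,
\[
s(E)=d(E)=\max\Big\{0,\ 1-\frac{L(E)}{\beta(\alpha)}\Big\}.
\]
\end{thm}

For an individual potential we have

\begin{thm}\label{thmAll}
Let $V$ be real analytic and $\alpha$ irrational.
\begin{enumerate}
\item For every $\theta$ and $\mu$-a.e.\ supercritical $E$, $\ D_1(E)\le s(E)\le d(E)\le D_{2\omega(E)}(E)$.
\item For a.e.\ $\theta$ and $\mu$-a.e.\ supercritical $E$, $\ D_1(E)\le s(E)\le d(E)\le D_{\omega(E)}(E)$.
\end{enumerate}
In particular, for a.e.\ $\theta$, $s=d=D_1$ holds $\mu$-a.e.\ on the set of supercritical energies of acceleration one. The upper bound in part 2 is attained for every value of $\omega$, $L>0$ and $\beta$.
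\end{thm}

Thus the formula of Theorem \ref{thmTyp} is false for some analytic potentials. Our counterexamples have period $1/\omega$. We do not know whether the formula holds for every $V$ of minimal period one, or whether the constant $2\omega$ in part 1 is optimal.

\subsection{Spectral singularity and proof of Theorems \ref{thmTyp} and \ref{thmAll}}

Let $\Delta_n(E,\theta)$ be the discriminant of the periodic potential $V(\theta+kp_n/q_n)$. Its natural size is $e^{L(E)q_n}$, and the upper bounds depend on the order to which it nearly vanishes in $\theta$. For supercritical $E$, we say that $(\theta,E)$ has \emph{order at most $m$} if
\begin{equation}\label{order}
\max_{0\le j\le m}|\partial_\theta^j\Delta_n(E,\theta)|\ge e^{(L(E)-o(1))q_n}
\end{equation}
along every subsequence of $n$ on which $\liminf\beta_n>0$.

\begin{thm}\label{thmS}
For every $\theta$, the following holds for $\mu$-a.e.\ supercritical $E$ and every $m\ge1$: if $(\theta,E)$ has order at most $m$, then $d(E)\le D_m(E)$.
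\end{thm}

\begin{thm}\label{thmO}
For all supercritical $E$, the order of $(\theta,E)$ is
\begin{enumerate}
\item at most $2\omega(E)$, for every $V$ and every $\theta$;
\item at most $\omega(E)$, for every $V$ and a.e.\ $\theta$;
\item at most $1$, for $V=V_0+W$ with $\PP$-a.e.\ $W$, and a.e.\ $\theta$.
\end{enumerate}
The exceptional sets do not depend on $E$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{thmTyp} and \ref{thmAll}]
Since $V$ is Lipschitz, $V(\theta+k\alpha)$ is $\beta'$-almost periodic with parameter $1$ for every $0<\beta'<\beta(\alpha)$. Moreover $\Lambda(E)=L(E)$, by (P2) below. For $\epsilon=1$ the minimum in \eqref{low} is its first term, so $s\ge D_1$. The upper bounds follow from Theorems \ref{thmS} and \ref{thmO}. Optimality is shown in Section \ref{secEx}.
\end{proof}

\subsection{Other dimensions; the almost Mathieu operator and transport}

The spectral dimension of $\mu|_S$ in the sense of \cite{JZ} is the essential infimum of $s$ on $S$. Our estimates remain valid if $M$ is replaced by the Borel transform of $\mu|_S$: the lower bound comes from an estimate of $\int|x-z|^{-1}d\mu(x)$, and $d$ is a.e.\ unchanged by restriction. The lower and upper packing dimensions of $\mu|_S$ are the essential infimum and supremum of $d$. Every spectral measure $\mu_\varphi$, $\varphi\in\ell^2(\Z)$, is absolutely continuous with respect to $\mu$. By differentiation of measures, its local packing dimension equals $d(E)$ for $\mu_\varphi$-a.e.\ $E$.

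Following \cite{JLT}, call $\theta$ \emph{$\alpha$-Diophantine} if $\|2\theta-k\alpha\|_{\R/\Z}\ge c|k|^{-\nu}$ for some $c,\nu>0$ and all $k\ne0$.

\begin{cor}\label{corAMO}
Let $V(x)=2\lambda\cos2\pi x$ with $\lambda>1$, and let $\theta$ be $\alpha$-Diophantine. Then $\mu$-a.e.
\[
s(E)=d(E)=\max\{0,\ 1-\log\lambda/\beta(\alpha)\}.
\]
This number is the packing dimension of $\mu_\varphi$ for every $\varphi\neq0$.
\end{cor}

\begin{proof}
Here $L=\log\lambda$ on $\Sigma$ \cite{BJ}. Write $p/q=p_n/q_n$. Chambers' formula says that $\Delta_n(E,\theta)$ is a function of $E$ plus $\pm2\lambda^q\cos2\pi q\theta$, so $|\partial_\theta\Delta_n|=4\pi q\lambda^q|\sin2\pi q\theta|$. Let $l$ be an integer nearest to $2q\theta$, and choose $1\le k\le q$ with $kp\equiv l\pmod q$. Then
\[
cq^{-\nu}\le\|2\theta-k\alpha\|_{\R/\Z}\le q^{-1}\|2q\theta\|_{\R/\Z}+q_{n+1}^{-1}.
\]
Hence \eqref{order} holds with $m=1$. Apply Theorems \ref{thmAll} and \ref{thmS}.
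\end{proof}

Upper transport exponents dominate the packing dimension of the spectral measure \cite{GSB}. Thus, for $\lambda>1$ and every $\theta$, all upper transport exponents of the almost Mathieu operator are at least $1-\log\lambda/\beta$.

\medskip
Theorem \ref{thmC} is proved in Section \ref{secC}, Theorem \ref{thmS} in Section \ref{secS}, and Theorem \ref{thmO} in Section \ref{secO}. Section \ref{secEx} contains the examples showing optimality. Two elementary lemmas are proved in the Appendix.

\subsection{Preliminaries}

For a solution of $Hu=Eu$ put $U(k)=(u(k+1),u(k))^T$. Then $U(k)=A(k)U(k-1)$, where $A(k)=\left(\begin{smallmatrix}E-V(k)&-1\\1&0\end{smallmatrix}\right)$, and $U(l)=T(l,k)U(k)$. In the quasiperiodic case, $A^\alpha_k(\theta,E)$ denotes $T(k,0)$ for frequency $\alpha$ and phase $\theta$. We use the following known facts.

\begin{itemize}
\item[(P1)] For $\mu$-a.e.\ $E$ there is a real solution with $|U(0)|=1$ and $\sum_{|k|\le N}u(k)^2\le C N\log^2N$ for all $N\ge2$ (Shnol's theorem; see \cite{LS}).

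\item[(P2)] If a continuous cocycle over an irrational rotation has Lyapunov exponent less than $a$, then $\max_\theta\|A_k(\theta)\|<e^{ak}$ for some $k$ \cite{F}. This is an open condition. Hence $\|A_l\|\le Ce^{al}$ for all $l\ge0$, uniformly over nearby frequencies and $C^0$-close cocycles.

\item[(P3)] The Lyapunov exponent of analytic cocycles is jointly continuous in the frequency and the cocycle at every irrational frequency \cite{BJ,AJS}.

\item[(P4)] For real $E$ and small $|y|$, the Lyapunov exponent with the phase shifted by $iy$ is $L(E)+2\pi\omega(E)|y|$. Here $\omega(E)$ is an integer, and $\omega(E)\ge1$ if $E$ is supercritical \cite{A}.

\item[(P5)] (Floquet theory.) Let $q=q_n$, and let $H^{(n)}$ have potential $V(\theta+kp_n/q_n)$. The discriminant $\Delta_n=\tr A_q^{p_n/q_n}$ is $1/q$-periodic in $\theta$, and $\sigma(H^{(n)})=\{E\in\R:|\Delta_n|\le2\}$. For real $\theta$,
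\[
\Delta_n(E,\theta)=\prod_{j=1}^q(E-E_j(\theta)),\qquad E_1(\theta)<\dots<E_q(\theta).
\]
The $E_j$ are the eigenvalues of $H^{(n)}$ on sequences with $\phi(k+q)=i\phi(k)$. They are real analytic and $1/q$-periodic, and $|E_j'|\le\|V'\|_\infty$. Finally, $|\partial_E\Delta_n(E_j(\theta),\theta)|\ge q$. This follows by differentiating $\Delta_n=2\cos q\varkappa$ in the quasimomentum $\varkappa$, since $|dE/d\varkappa|\le2$.
\end{itemize}
We write $Z_n(\theta)=\{E_1(\theta),\dots,E_q(\theta)\}$. We also need the following.

\begin{lemma}\label{lemT}
Let $f$ be holomorphic with $|f|\le B$ on $|z-\theta|<r$, and let $a=\max_{j\le m}|f^{(j)}(\theta)|$. There are $c,C>0$, depending only on $m$ and $r$, with the following properties.
\begin{enumerate}
\item If $|x-\theta|\le c$, then $|f(x)|\le3a+CB|x-\theta|^{m+1}$.
\item If $0<h\le ca/B$, then among any $m+1$ points of $[\theta-h,\theta+h]$ at mutual distances at least $h/(2m+2)$ there is one where $|f|\ge cah^m$.
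\end{enumerate}
\end{lemma}

\section{Spectral continuity}\label{secC}

\subsection{Proof of Theorem \ref{thmC}}

Fix $0<\Lambda_0<\beta$ and $C_0\ge1$, and let
\[
S=\{E\in\R:\|T(l,k;E)\|\le C_0e^{\Lambda_0|l-k|}\text{ for all }k,l\}.
\]
Choose $\xi,\sigma>0$ with
\[
2\sigma<\xi<\epsilon\beta,\qquad \xi+5\sigma<\beta-\Lambda_0.
\]
In this section $q=q_n$ is a large almost period from \eqref{ap}, $\kappa=e^{-\sigma q}$, and $t(E)=\tr T(q,0;E)$. As in \cite{JZ}, the first step is to show that $T(q,0)$ is elliptic at spectrally typical energies. Here we do so with an arbitrarily small exponent $\sigma$.

\begin{lemma}\label{lemTr}
$\mu\{E\in S:|t(E)|>2-\kappa\}\le C\kappa^{2/5}$.
\end{lemma}

\begin{lemma}\label{lemGr}
Let $E\in S$, $|t(E)|\le2-\kappa$ and $4q\le\ell\le e^{\xi q}$. Every real solution with $|U(0)|=1$ satisfies
\[
\frac{\kappa\ell}{64q}\le\sum_{k=0}^\ell u(k)^2\le\frac{C\ell e^{2\Lambda_0q}}{\kappa}.
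\]
\end{lemma}

The passage from solutions to measures uses a variant of the inequalities of \cite{JL,KKL}, proved in the Appendix.

\begin{lemma}\label{lemJL}
Suppose that $0<a\le\sum_{k=0}^\ell u(k)^2\le b$ for all real solutions at energy $E$ with $|U(0)|=1$. Then $\mu(I(E,r))\le4/a+4r^2b$ for all $r>0$.
\end{lemma}

\begin{proof}[Proof of \eqref{low}]
By Lemma \ref{lemTr} and the Borel--Cantelli lemma, for $\mu$-a.e.\ $E\in S$ we have $|t(E)|\le2-\kappa$ for all large $n$. Put $\eta=e^{-(\xi+\Lambda_0)q}$. For $\eta\le r\le e^{-\Lambda_0q}/(4q)$, Lemmas \ref{lemGr} and \ref{lemJL} with $\ell=\lfloor e^{-\Lambda_0q}/r\rfloor$ give
\[
\mu(I(E,r))\le Cqe^{(\Lambda_0+\sigma)q}\,r .
\]
For larger $r$ this is trivial, since $\mu(\R)=2$. Summing over dyadic $r$, we get
\[
\int\frac{d\mu(x)}{|x-E-i\eta|}\le Cq^2e^{(\Lambda_0+\sigma)q}.
\]
Hence $s(E)\ge(\xi-\sigma)/(\xi+\Lambda_0)$. Every $E$ with $\Lambda(E)<\Lambda_0$ lies in $S$ for some integer $C_0$. Now let $\sigma\downarrow0$, $\xi\uparrow\min\{\epsilon\beta,\beta-\Lambda_0\}$ and $\Lambda_0\downarrow\Lambda(E)$ through rational values.
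\end{proof}

\subsection{A three-term recurrence}

Let $E\in S$, and put $B(k)=T(k+q,k)$, $t_k=\tr B(k)$ and $\delta=qC_0^2e^{(\Lambda_0-\beta)q}$. For large $q$ we have $\delta e^{\xi q}\le\kappa^5$. Let $|k|\le2e^{\xi q}$.

Telescoping and \eqref{ap} give $\|B(k)-B(k-q)\|\le\delta$. The inverse of a unimodular $2\times2$ matrix is its adjugate, so the inverses also differ by at most $\delta$. Since $B(k)+B(k)^{-1}=t_k\mathrm{Id}$, every solution satisfies
\begin{equation}\label{rec}
U(k+q)+U(k-q)=t_kU(k)+R_kU(k),\qquad \|R_k\|\le\delta,
\end{equation}
where $R_k=B(k-q)^{-1}-B(k)^{-1}$. This use of the Cayley--Hamilton theorem is the one underlying the sharp Gordon lemma of \cite{AYZ}.

Next, $t_{k+1}=\tr\big(A(k+1)^{-1}A(k+q+1)B(k)\big)$. The matrix $A(k+1)^{-1}A(k+q+1)$ differs from the identity in a single entry, by at most $e^{-\beta q}$. Therefore
\begin{equation}\label{tk}
|t_{k+1}-t_k|\le\delta,\qquad |t_{k+q}-t_k|\le2\delta,\qquad |t_k-t(E)|\le2\kappa^5 .
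\end{equation}

\subsection{Proof of Lemma \ref{lemTr}}

For a periodic operator, $t(H)$ is the sum of the shifts by $q$ and $-q$ \cite{DKS}. We use an approximate version of this identity, localized in energy.

The second row of \eqref{rec} is a linear relation, valid for all solutions, whose coefficients are polynomials in $E$. The vectors $\delta_k$ satisfy the eigenvalue recursion with $H$ in place of $E$, so they satisfy the same relation. Thus, if $Y\subset S$ is Borel and $P=\chi_Y(H)$,
\[
\|P\delta_{k+q}+P\delta_{k-q}-t(H)P\delta_k\|\le2\kappa^5+2\delta\le\kappa^4,\qquad |k|\le2e^{\xi q}.
\]
Fix $j\in\{0,1\}$ and put $x_i=P\delta_{j+iq}$, so that $\mu_j(Y)=\|x_0\|^2$. Below we only use $|i|\le\lceil\kappa^{-2}\rceil$, which is allowed because $2\sigma<\xi$.

\emph{The hyperbolic case: $Y=\{E\in S:|t|\ge2+\kappa\}$.} The numbers $a_i=\|x_i\|\in[0,1]$ satisfy
\[
a_{i+1}+a_{i-1}-2a_i\ge\kappa a_i-\kappa^4 .
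\]
Let $N=\lceil\kappa^{-2}\rceil$. Multiply by $N-|i|$ and sum over $|i|<N$. This gives $2\ge a_N+a_{-N}-2a_0\ge\kappa Na_0-N^2\kappa^4$, so $a_0\le6\kappa$.

\emph{The nearly parabolic case: $Y=\{E\in S:|t\mp2|\le\kappa\}$.} The vectors $y_i=(\pm1)^ix_i$ satisfy $\|y_{i+1}+y_{i-1}-2y_i\|\le2\kappa$. Hence $\|y_i+y_{-i}-2y_0\|\le2\kappa i^2$. Average this over $1\le i\le N=\lceil\kappa^{-2/5}\rceil$. Since the $\delta_k$ are orthonormal, $\|\sum_{i=1}^N(y_i+y_{-i})\|\le\sqrt{2N}$. Therefore
\[
2\|y_0\|\le\sqrt{2/N}+2\kappa N^2\le C\kappa^{1/5}.
\]
These three sets $Y$ cover the set in the lemma. \qed

\subsection{Proof of Lemma \ref{lemGr}}

We use an almost conserved quadratic form, as in Weidmann's treatment of potentials of bounded variation \cite{We}. Fix $0\le j<q$, and put
\[
W_i=U(j+iq),\qquad N_i=|W_i|^2+|W_{i-1}|^2,\qquad Q_i=N_i-t_{j+iq}\langle W_i,W_{i-1}\rangle .
\]
For $0\le iq\le e^{\xi q}$ we have $|t_{j+iq}|\le2-\kappa/2$ by \eqref{tk}, so $\kappa N_i/4\le Q_i\le2N_i$.

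The form $|X|^2+|X'|^2-t\langle X,X'\rangle$ is invariant under $(X,X')\mapsto(tX-X',X)$. So \eqref{rec} and \eqref{tk} give
\[
|Q_{i+1}-Q_i|\le C\delta N_i\le4C\delta\kappa^{-1}Q_i .
\]
As $\delta e^{\xi q}/\kappa\to0$, we get $1/2\le Q_i/Q_0\le2$ in this range. Hence
\[
\kappa N_0/16\le N_i\le16N_0/\kappa .
\]
For each $j$ we have $N_0\le2C_0^2e^{2\Lambda_0q}$, which gives the upper bound. For $j=0$ we have $N_0\ge1$. Summing $N_i\ge\kappa/16$ over $1\le i\le(\ell-1)/q$ gives the lower bound. \qed

\section{Spectral singularity}\label{secS}

From now on $q=q_n$ is a continued fraction denominator. Potentials are regarded as elements of the space of bounded holomorphic functions on a fixed strip, real on $\R$.

\subsection{Periodic approximants}

The next lemma rests on the truncation of the Fourier series of $\Delta_n$ used in \cite{A,JM}. For related zero counts in terms of the acceleration, see \cite{HS}.

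\begin{lemma}\label{lemLoc}
Let $E_0$ be supercritical for a potential $V_1$, with Lyapunov exponent $L_0$ and acceleration $\omega$, and let $\sigma>0$. There are $r,C>0$ and a neighborhood $\cV$ of $V_1$ such that the following statements hold for all large $n$, uniformly in $V\in\cV$, $E\in\cI=(E_0-r,E_0+r)$ and $\theta\in\R$.
\begin{itemize}
\item[(a)] $\|A^{\alpha'}_k(z,E')\|\le Ce^{(L_0+\sigma)k}$ for $k\ge0$, $\alpha'\in\{\alpha,p_n/q_n\}$, $|\operatorname{Im}z|\le r$ and complex $E'$ with $|E'-E_0|\le3r$.
\item[(b)] $\max_{j\le2\omega}|\partial_\theta^j\Delta_n(E,\theta)|\ge e^{(L_0-\sigma)q}$.
\item[(c)] $\Delta_n(E,\cdot)$ has at most $2\omega$ zeros in $[0,1/q)$.
\item[(d)] $|\Delta_n(E+i\eta,\theta)|\ge e^{(L_0-2\sigma)q}\eta^{2\omega}$ for $0<\eta\le e^{-3\sigma q}$.
\item[(e)] At most $2\omega$ points of $Z_n(\theta)$ lie within $e^{-4\sigma q}$ of $E$.
\end{itemize}
\end{lemma}

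\begin{proof}
Part (a) is (P2).

Fix $y>0$ so small that (P4) holds at $(V_1,E_0)$, and let $0<\sigma'<\min\{\sigma/2,\pi y\}$. Write $\Delta_n(E,\theta)=\sum_lc_le^{2\pi ilq\theta}$. After shrinking $\cV$ and $r$, (P2) on the lines $\operatorname{Im}\theta=\pm y$ gives
\[
|c_l|\le Ce^{(L_0+\sigma')q-2\pi(|l|-\omega)yq}.
\]
Let $G=\max_{\theta\in\R}|\Delta_n(E,\theta)|$. The Lyapunov exponent at frequency $p_n/q_n$ is at most $q^{-1}\log(G+1)$, so (P3) gives $G\ge e^{(L_0-\sigma')q}$.

It follows that, uniformly on $|\operatorname{Im}x|\le1$, the function $\Delta_n(E,x/q)/G$ is within $o(1)$ of a trigonometric polynomial of degree at most $\omega$ and supremum norm one on $\R$. These polynomials form a compact set. Each has at most $2\omega$ zeros per period, counted with multiplicity. Compactness gives (b), and Hurwitz's theorem gives (c).

For (d), let $h=\eta/(q(1+\|V'\|_\infty))$. By (a), (b) and Lemma \ref{lemT}, there is $\theta'$ with $|\theta'-\theta|\le h$ and $|\Delta_n(E,\theta')|\ge ce^{(L_0-\sigma)q}h^{2\omega}$. Since
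\[
|E-E_j(\theta')|\le(1+1/q)|E+i\eta-E_j(\theta)|,
\]
we have $|\Delta_n(E,\theta')|\le e|\Delta_n(E+i\eta,\theta)|$, and (d) follows.

If (e) fails, then for $\eta=e^{-4\sigma q}$ the product formula and (a) give
\[
|\Delta_n(E+i\eta,\theta)|\le(2\eta/r)^{2\omega+1}|\Delta_n(E+ir,\theta)|\le C\eta^{2\omega+1}e^{(L_0+\sigma)q}.
\]
This contradicts (d).
\end{proof}

When $(V,E)$ is fixed, we center the lemma at $(V,E)$ and take $\sigma$ arbitrarily small. The estimates then hold with $L(E)\pm o(1)$ in the exponents. In particular, if \eqref{order} holds, Lemma \ref{lemT} applies to $\Delta_n(E,\cdot)$ for every exponentially small $h$.

\subsection{Proof of Theorem \ref{thmS}}

We may assume $\beta<\infty$. Fix $\theta$. We bound $\mu(I(E,\eps))$ from below in two ways. The first uses barriers on both sides of the origin.

\begin{lemma}\label{lemBar}
Let $E$ satisfy (P1), let $N\ge N(E)$, and let $0<\eps<1$. Suppose that each of $[1,N]$ and $[-N,-1]$ contains an interval $[a,b]$ with $\|T(b,a)\|\ge N^4\eps^{-2}$. Then $\mu(I(E,\eps))\ge c/(N\log^2N)$, where $c=c(E)>0$.
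\end{lemma}

The second is a covering argument.

\begin{lemma}\label{lemCov}
For $\mu$-a.e.\ $E$, all large $n$, and all $\eps,R\in[2^{-q^2},1]$,
\[
\dist(E,Z_n(\theta))\le R\quad\Longrightarrow\quad\mu(I(E,\eps))\ge q^{-8}\min\{1,\eps/R\}.
\]
\end{lemma}

Weak barriers exist at every scale. The next statement is essentially contained in \cite[Section 3]{JZ}.

\begin{lemma}\label{lemCrude}
If $L(E)>0$, there is $c_1>0$ such that, for large $n$, each of $[1,2q]$ and $[-2q,-1]$ contains an interval $[a,b]$ with $\|T(b,a)\|\ge e^{c_1q}$.
\end{lemma}

The sharp exponent comes from the scales at which $\beta_n$ is not small.

\begin{lemma}\label{lemRes}
Let $E$ be supercritical and satisfy (P1), and let $(\theta,E)$ have order at most $m$. Let $b_0>0$, $\Gamma>0$ and $0<2\zeta<\min\{b_0,L(E)/m\}$. Put $w_n=\min\{L(E)/m,\beta_n\}$. For all large $n$ with $\beta_n\ge b_0$:
\begin{enumerate}
\item $\dist(E,Z_n(\theta))\le e^{-(w_n-\zeta)q}$;
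\item for some $N$ with $q\le N\le3qe^{(\beta_n-w_n+\zeta)q}$, each of $[1,N]$ and $[-N,-1]$ contains an interval $[a,b]$ with $\|T(b,a)\|\ge e^{\Gamma q}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmS}]
Let $E$ be supercritical, satisfy (P1) and Lemma \ref{lemCov}, and have order at most $m$. Fix $\gamma>0$. Given a small $\eps$, choose $n$ with $q_{n+1}^{-1/\gamma}<\eps\le q_n^{-1/\gamma}$, and write $\eps=e^{-xq}$.

If $x\le c_1/3$, Lemmas \ref{lemCrude} and \ref{lemBar} give $\mu(I(E,\eps))\ge q^{-2}\ge\eps^{2\gamma}$.

Otherwise $c_1/3<x<\beta_n/\gamma$, so $\beta_n\ge b_0:=c_1\gamma/3$. Apply Lemma \ref{lemRes} with a small $\zeta$ and $\Gamma=(4+2/\gamma)(\beta+1)$. Part 1 and Lemma \ref{lemCov} give
\[
-q^{-1}\log\mu(I(E,\eps))\le(x-w_n)_++\zeta+o(1).
\]
In part 2 we have $N^4\eps^{-2}\le e^{\Gamma q}$, so Lemma \ref{lemBar} gives
\[
-q^{-1}\log\mu(I(E,\eps))\le\beta_n-w_n+\zeta+o(1).
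\]
Use the first bound if $x\le\beta_n$ and the second if $x>\beta_n$. In both cases
\[
\frac{\log\mu(I(E,\eps))}{\log\eps}\le1-\frac{w_n}{\beta_n}+\frac{3\zeta}{c_1}+o(1)\le D_m(E)+\frac{3\zeta}{c_1}+o(1).
\]
Let $\zeta\downarrow0$, and then $\gamma\downarrow0$.
\end{proof}

\subsection{Proof of Lemmas \ref{lemBar}--\ref{lemCrude}}

\begin{proof}[Proof of Lemma \ref{lemBar}]
Let $u$ be given by (P1), and let $\varrho_k=|U(k)|$. Use the positively oriented orthonormal frames with first vectors $U(k)/\varrho_k$. In these frames $A(k)$ is upper triangular, with diagonal entries $(\varrho_k/\varrho_{k-1})^{\pm1}$ and a bounded corner entry $c_k$. The corner entry of $T(b,a)$ is then $\sum_{a<k\le b}c_k\varrho_a\varrho_b/(\varrho_k\varrho_{k-1})$. Therefore
\[
\|T(b,a)\|\le CN\,\frac{\max_{[a,b]}\varrho_k^2}{\min_{[a,b]}\varrho_k^2}\le\frac{CN^2\log^2N}{\min_{[a,b]}\varrho_k^2}.
\]
So there are $k_-\in[-N,-1]$ and $k_+\in[1,N]$ with $\varrho_{k_\pm}\le\eps/4$.

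Let $\phi=u\chi_{(k_-,k_+]}$ and $P=\chi_{I(E,\eps)}(H)$. Then $\|(H-E)\phi\|^2=\varrho_{k_-}^2+\varrho_{k_+}^2$, so $\|(1-P)\phi\|\le1/2$. The unit vector $v=u(0)\delta_0+u(1)\delta_1$ satisfies $\langle v,\phi\rangle=1$. Hence
\[
\tfrac12\le|\langle Pv,\phi\rangle|\le\mu(I(E,\eps))^{1/2}\|\phi\|.
\]
Finally, $\|\phi\|^2\le CN\log^2N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemCov}]
The $R$-neighborhood of $Z_n(\theta)$ is covered by $3q\max\{1,R/\eps\}$ intervals of length $\eps$. Hence the set of its points $E$ with $\mu(I(E,\eps))<q^{-7}\min\{1,\eps/R\}$ has $\mu$-measure at most $3q^{-6}$. Sum over the $(q^2+1)^2$ dyadic pairs $(\eps,R)$ and apply the Borel--Cantelli lemma. Passing to arbitrary $\eps$ and $R$ costs a factor of $4$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemCrude}]
Let $f_k$ be the sum of the squares of the entries of $A_k^\alpha(\cdot,E)$. It is bounded by $e^{Ck}$ on a fixed strip, so on $\T$ it is within $1$ of a real trigonometric polynomial of degree at most $C'k$. Also $\max_\T f_k\ge e^{2kL(E)}$. By Bernstein's inequality, for large $k$ we have $\|A_k^\alpha\|\ge e^{kL(E)/2}$ on an interval of length $c/k$, where $0<c\le1$. Take $k=\lfloor cq/3\rfloor$. The interval then has length at least $3/q$, so it contains one of any $q$ consecutive points of the orbit.
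\end{proof}

\subsection{Proof of Lemma \ref{lemRes}}

Write $L=L(E)$ and $h=e^{-(w_n-\zeta)q}$. Then $h\le e^{-\zeta q}$ and $e^{Lq}h^m\ge e^{m\zeta q}$.

\emph{Part 1.} Suppose that $\dist(E,Z_n(\theta))>h$. Let $E',\theta'$ be real, with
\[
|E'-E|\le\frac h{2q},\qquad|\theta'-\theta|\le\frac h{2q(1+\|V'\|_\infty)}.
\]
Each ratio $|E'-E_j(\theta')|/|E-E_j(\theta)|$ lies in $[1-1/q,1+1/q]$. So all the values $|\Delta_n(E',\theta')|$ are comparable, up to an absolute constant. By \eqref{order} and Lemma \ref{lemT}, one of them is at least $e^{(m\zeta-o(1))q}$. Hence $|\Delta_n(E',\theta)|>3$ for all these $E'$.

It follows that $\dist(E,\sigma(H^{(n)}))\ge h/(2q)$, and that the smaller Floquet multiplier at $E$ has modulus at most $1/2$. For $j\in\{0,1\}$, the vector $g=(H^{(n)}-E)^{-1}\delta_j$ coincides with a decaying Floquet solution on each side of $j$. Thus $|g(k)|\le Cqh^{-1}2^{-|k|/q}$.

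The potentials of $H$ and $H^{(n)}$ differ at site $k$ by at most $C|k|/(qq_{n+1})$, and the solution in (P1) satisfies $|u(k)|\le C(1+|k|)$. Therefore
\[
|u(j)|=\Big|\sum_kg(k)\big((H^{(n)}-H)u\big)(k)\Big|\le Cq^3h^{-1}e^{-\beta_nq}\le Cq^3e^{-\zeta q}.
\]
This contradicts $|U(0)|=1$.

\emph{Part 2.} Fix an integer $K$ with $Km\zeta>\Gamma$. Put $m'=Km$ and $F(z)=\tr A^\alpha_{Kq}(z,E)$. We first transfer \eqref{order} to the true frequency, in the form
\begin{equation}\label{F}
\max_{j\le m'}|F^{(j)}(\theta)|\ge e^{(KL-o(1))q}.
\end{equation}
Let $0<\tau<\min\{L/m,b_0/m'\}$. By Lemma \ref{lemT}, there is a real $x$ with $|x-\theta|\le e^{-\tau q}$ and $|\Delta_n(E,x)|\ge e^{(L-m\tau-o(1))q}$. Then
\[
|\tr A_{Kq}^{p_n/q_n}(x,E)|\ge(|\Delta_n(E,x)|/2)^K\ge e^{(KL-m'\tau-o(1))q}.
\]
By telescoping and Lemma \ref{lemLoc}(a), this trace differs from $F(x)$ by at most $e^{(KL-\beta_n+o(1))q}$. This is negligible, since $m'\tau<b_0\le\beta_n$. The remainder in part 1 of Lemma \ref{lemT}, applied to $F$, is at most $e^{(KL-(m'+1)\tau+o(1))q}$, which is also negligible. So the left side of \eqref{F} is at least $e^{(KL-m'\tau-o(1))q}$. As $\tau$ is arbitrarily small, \eqref{F} follows.

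Let $\varsigma=\|q\alpha\|_{\R/\Z}$, so that $\frac12e^{-\beta_nq}<\varsigma<e^{-\beta_nq}$. Let $N_0=\lfloor h/((m'+1)\varsigma)\rfloor$. Since $h/\varsigma\ge e^{\zeta q}$, we have $N_0>K$ for large $n$. For either choice of sign, the points
\[
\theta\pm iN_0q\alpha\pmod 1,\qquad 1\le i\le m'+1,
\]
lie within $h$ of $\theta$ and are $h/(2m'+2)$-separated. By \eqref{F} and Lemma \ref{lemT}, at one of them
\[
|F|\ge e^{(KL-o(1))q}h^{Km}\ge e^{(Km\zeta-o(1))q}\ge2e^{\Gamma q}.
\]
For that $i$, put $a=\pm iN_0q$ and $b=a+Kq$. Then $\|T(b,a)\|\ge e^{\Gamma q}$. Finally, take $N=(m'+1)N_0q+Kq$, which is at most $3qe^{(\beta_n-w_n+\zeta)q}$. \qed

\section{Elimination of resonances}\label{secO}

\subsection{Proof of Theorem \ref{thmO}}

Part 1 is Lemma \ref{lemLoc}(b). For the other two parts we consider two properties of $(\theta,E)$. Each is required to hold for every $\tau>0$ and all $n\ge n(\tau,\theta,E)$.
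\begin{itemize}
\item[(F)] $|E_j'(\theta')|\ge e^{-\tau q}$ whenever $|\theta'-\theta|\le e^{-\tau q}$ and $|E_j(\theta')-E|\le e^{-\tau q}$.
\item[(S$_m$)] At most $m$ points of $Z_n(\theta)$ lie within $e^{-\tau q}$ of $E$.
\end{itemize}
Both conditions become weaker as $\tau$ grows, so it is enough to check rational $\tau$.

\begin{lemma}\label{lemFS}
If $E$ is supercritical and (F) and (S$_m$) hold, then $(\theta,E)$ has order at most $m$.
\end{lemma}

\begin{lemma}\label{lemPh}
For every $V$ and a.e.\ $\theta$, (F) and (S$_{\omega(E)}$) hold at all supercritical $E$.
\end{lemma}

\begin{lemma}\label{lemPot}
For $\PP$-a.e.\ $W$ and a.e.\ $\theta$, the potential $V_0+W$ satisfies (S$_1$) at all supercritical $E$.
\end{lemma}

Parts 2 and 3 of Theorem \ref{thmO} follow at once from these lemmas. \qed

\begin{proof}[Proof of Lemma \ref{lemFS}]
Let $\omega=\omega(E)$ and $L=L(E)$. Fix $\tau>0$, and put $h=e^{-(2\omega+m+1)\tau q}$.

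If $E_j$ comes within $h$ of $E$ on $[\theta,\theta+h]$, then it stays within $e^{-\tau q}$ of $E$ there. By (F), it is then monotone with slope at least $e^{-\tau q}$ in absolute value. So, for each $j$, the set of $\theta'\in[\theta,\theta+h]$ with $|E_j(\theta')-E|\le he^{-\tau q}/(4q)$ has measure at most $h/(2q)$. Choose $\theta'$ outside these $q$ sets.

By (S$_m$), at most $m$ points of $Z_n(\theta')$ lie within $e^{-\tau q}/2$ of $E$. Put $\eta=e^{-\tau q}/(2q)$. The ratio $|E-E_j(\theta')|/|E+i\eta-E_j(\theta')|$ is at least $he^{-\tau q}/(4q)$ for these points, and at least $(1+q^{-2})^{-1/2}$ for the others. By Lemma \ref{lemLoc}(d),
\[
|\Delta_n(E,\theta')|\ge\frac12\Big(\frac{he^{-\tau q}}{4q}\Big)^m|\Delta_n(E+i\eta,\theta')|\ge e^{(L-(2\omega+m)\tau-o(1))q}h^m .
\]
This dominates the Taylor remainder $e^{(L+o(1))q}h^{m+1}$. By part 1 of Lemma \ref{lemT},
\[
\max_{j\le m}|\partial_\theta^j\Delta_n(E,\theta)|\ge e^{(L-C\tau-o(1))q},\qquad C=C(m,\omega).
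\]
Let $\tau\downarrow0$.
\end{proof}

\subsection{Almost every phase: proof of Lemma \ref{lemPh}}

Fix $\tau>0$ and an integer $\omega\ge1$. Cover the supercritical energies of acceleration $\omega$ by countably many intervals $\cI$ from Lemma \ref{lemLoc}, centered at such energies, with $\sigma=\tau/(100\omega)$. It suffices to treat one interval $\cI$.

\emph{Flat pieces.} We count them by means of a resultant, a tool used for related purposes in \cite{GS}. Choose $\kappa\in[e^{-\tau q},2e^{-\tau q}]$ at distance at least $e^{-\tau q}/(2q+2)$ from all the numbers $|E_j'(0)|$. Put
\[
R(\theta)=\prod_{j=1}^q\big[(\partial_\theta\Delta_n)^2-\kappa^2(\partial_E\Delta_n)^2\big](E_j(\theta),\theta).
\]
This expression is symmetric in the roots of $\Delta_n(\cdot,\theta)$, and these roots stay bounded for $\theta$ in a fixed strip. So $R$ is holomorphic on a fixed strip, where $|R|\le e^{Cq^2}$. For real $\theta$, the $j$th factor equals $(\partial_E\Delta_n)^2(E_j'^2-\kappa^2)$. By (P5), $|R(0)|\ge e^{-Cq^2}$.

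By Jensen's formula, $R$ has at most $Cq^2$ zeros in $[0,1]$. They cut $[0,1]$ into intervals on each of which every function $|E_j'|-\kappa$ has constant sign. Call such an interval $J$ \emph{flat} if, for some $j$, $|E_j'|<\kappa$ on $J$ and $E_j(J)$ contains a point $E\in\cI$.

In that case $|E_j-E|\le\kappa$ on $J$. By Lemma \ref{lemLoc}(a) and Cauchy's estimate, $|\Delta_n(E,\cdot)|\le C\kappa e^{(L_0+\sigma)q}$ on $J$. Apply Lemma \ref{lemT} at the midpoint of $J$, using Lemma \ref{lemLoc}(b) and $h=\min\{|J|/2,e^{-3\sigma q}\}$. We get $h^{2\omega}\le C\kappa e^{2\sigma q}$, and hence $|J|\le2e^{-\tau q/(3\omega)}$.

The $e^{-\tau q}$-neighborhood in $\T$ of the union of the flat intervals therefore has measure at most $Cq^2e^{-\tau q/(3\omega)}$. Almost every $\theta$ avoids it for all large $n$. This gives (F) for all $E\in\cI$.

\emph{Clusters.} Let $e_j=\max_\theta E_j(\theta)$. We claim that
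\begin{equation}\label{strad}
E_{j+\omega}(\theta)\in\cI\quad\Longrightarrow\quad E_j(\theta)\le e_j\le E_{j+\omega}(\theta).
\end{equation}
Otherwise there is $E\in\cI$ with $E_{j+\omega}(\theta)<E<e_j$. Each of the $1/q$-periodic functions $E_j,\dots,E_{j+\omega}$ then takes the value $E$ at least twice per period. These points are distinct, since the zeros of $\Delta_n$ in $E$ are simple. This gives $2\omega+2$ zeros of $\Delta_n(E,\cdot)$ per period, contrary to Lemma \ref{lemLoc}(c).

Suppose now that $\omega+1$ points of $Z_n(\theta)\cap\cI$ lie in an interval of length $2e^{-2\tau q}$. By \eqref{strad}, there is $j$ with $E_j(\theta)\in\cI$ and $|E_j(\theta)-e_j|\le2e^{-2\tau q}$. If $\theta$ is not in the closure of a flat interval, then $|E_j'|>\kappa$ on the interval of the partition containing $\theta$. So the set of such $\theta$ has measure at most $Cq^3e^{-\tau q}$. The Borel--Cantelli lemma gives (S$_\omega$), with $2\tau$ in place of $\tau$, for all $E\in\cI$. \qed

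\subsection{Almost every potential: proof of Lemma \ref{lemPot}}

Varying the potential to remove resonances is an idea of Chan \cite{Ch}, and clusters of eigenvalues are split by perturbation in the level spacing estimates of Dietlein and Elgart \cite{DE}. The difficulty here is that the $k$th Fourier mode has amplitude only $e^{-\rho k}$. We show that trigonometric polynomials whose degree is a small multiple of $q$ already act as single-site perturbations.

Fix $\tau>0$, and fix a supercritical pair $(V_1,E_0)$ with data $L_0,\omega$. Choose $\tau_0,\nu,\sigma>0$ in this order, so that
\[
\tau_0=10^{-2\omega}\tau,\qquad \frac{40\omega^2\nu}{L_0}\le\min\Big\{\frac12,\frac{\tau_0}\rho\Big\},\qquad \sigma<\min\Big\{\frac\nu6,\frac{\tau_0}4\Big\}.
\]
Let $\cV$ and $\cI$ be given by Lemma \ref{lemLoc}, and let $\cI'$ be the middle half of $\cI$. We will prove that, for each $\theta$ and all large $n$,
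\begin{equation}\label{minami}
\PP\big\{V\in\cV,\text{ and }E_j(\theta)\in\cI',\ |E_j(\theta)-E_{j'}(\theta)|\le e^{-\tau q}\text{ for some }j\ne j'\big\}\le q^Ce^{-\tau_0q}.
\end{equation}
The support of $\PP$ is compact in the norm of a sufficiently narrow strip. So, for each $\tau$, countably many sets $\cV\times\cI'$ cover all supercritical pairs $(V_0+W,E)$. The lemma then follows from \eqref{minami}, the Borel--Cantelli lemma and Fubini's theorem.

\medskip
\emph{Step 1: eigenvectors are concentrated on few sites.} Let $\phi$ be an eigenvector as in (P5), normalized over one period, with eigenvalue $E\in\cI$. Put $g=2\nu q/L_0$. We claim that $|\phi|<e^{-\nu q}$ outside at most $4\omega$ arcs of radius $g$ in $\Z/q\Z$.

Suppose not, and let $\Phi(k)=(\phi(k+1),\phi(k))^T$. Then there are sites
\[
k_1<\dots<k_{4\omega+1}<k_{4\omega+2}=k_1+q
\]
with gaps $g_l=k_{l+1}-k_l\ge g$ and with $e^{-\nu q}\le|\Phi(k_l)|\le1$. Choose unitary frames whose first vectors are parallel to $\Phi(k_l)$, using the same frame at $k_1$ and $k_1+q$. In these frames the transfer matrix of $H^{(n)}$ from $k_l$ to $k_{l+1}$ is upper triangular. Its diagonal entries have modulus at most $e^{\nu q}$, and its norm is at most $Ce^{(L_0+\sigma)g_l}$.

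Replace $E$ by $E+i\eta$, where $\eta=e^{-\nu q}$. By Cauchy's estimate, the matrix changes by at most $C\eta e^{(L_0+\sigma)g_l}$. Now conjugate by the diagonal matrix that multiplies the upper right entry by $\eta^{1/2}$ and the lower left entry by $\eta^{-1/2}$. Since $\eta^{1/2}e^{L_0g}\ge e^{\nu q}$, the resulting matrix has norm at most $C\eta^{1/2}e^{(L_0+\sigma)g_l}$. Taking the trace of the product of the $4\omega+1$ matrices, we find
\[
|\Delta_n(E+i\eta,\theta)|\le C\eta^{2\omega+1/2}e^{(L_0+\sigma)q}.
\]
As $\nu>6\sigma$, this contradicts Lemma \ref{lemLoc}(d).

\medskip
\emph{Step 2: interpolation.} Let $X\subset\Z/q\Z$ be a union of at most $8\omega^2$ arcs of radius $g$. For large $q$ we have $|X|\le q/2$ and $\rho|X|\le\tau_0q$. Put $x_k=\theta+kp_n/q$, fix $k_0\in X$, and define
\[
Y(x)=\prod_{k\in X\setminus\{k_0\}}\frac{\sin^2\pi(x-x_k)}{\sin^2\pi(x_{k_0}-x_k)}.
\]
This is a real trigonometric polynomial of degree less than $|X|$. It equals $1$ at $x_{k_0}$ and vanishes at the other $x_k$, $k\in X$. We claim that $\|Y\|_\infty\le e^{o(q)}$, uniformly in $X$ and $k_0$.

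Let $G(x)=\log|2\sin\pi x|$ and $G_\delta=\max\{G,\log\delta\}$. Then $\int G=0$ and $0\le\int G_\delta\le C\delta$. The set $X$ consists of boundedly many intervals, and $p_n/q_n$ tends to an irrational number. So unique ergodicity gives
\[
\sum_{k\in X\setminus\{k_0\}}G_\delta(x-x_k)=|X|\int G_\delta+o(q),
\]
uniformly in $x$, $X$ and $k_0$. Hence $\sum G(x-x_k)\le C\delta q+o(q)$.

For the denominator, the differences $x_{k_0}-x_k$ are distinct nonzero multiples of $1/q$ modulo one. The function $G_\delta-G\ge0$ decreases with the distance to $\Z$. Therefore
\[
\sum G(x_{k_0}-x_k)\ge-o(q)-\sum_{l=1}^{q-1}(G_\delta-G)(l/q)\ge-o(q)-C\delta q .
\]
Since $\delta$ is arbitrary, the claim follows.

\medskip
\emph{Step 3: an isolated cluster.} Suppose that the event in \eqref{minami} occurs, and let $E\in\cI'$ be the first point of the close pair. For $0\le l\le2\omega$, let $N_l$ be the number of points of $Z_n(\theta)$ within $\varrho_l=\exp(-10^l\tau_0q)$ of $E$. By Lemma \ref{lemLoc}(e),
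\[
2\omega\ge N_0\ge\dots\ge N_{2\omega}\ge2 .
\]
So $N_l=N_{l+1}$ for some $l$. Put $\varrho=\varrho_l$. We obtain a cluster $E_j<\dots<E_{j'}$ of at least $2$ and at most $2\omega$ points, with
\begin{equation}\label{B1}
E_{j'}-E_j\le2\varrho^{10},\qquad \dist\big([E_j,E_{j'}],\ Z_n(\theta)\setminus[E_j,E_{j'}]\big)\ge\varrho/2 .
\end{equation}
Let $P$ be the spectral projection of the $q\times q$ matrix in (P5) onto this cluster. By Step 1 and the inequality $\tr P\ge2$, there are a set $X$ as in Step 2 and a site $k_0$ such that
\begin{equation}\label{B2}
\|\chi_{X^c}P\|^2\le2\omega qe^{-2\nu q},\qquad\|P\delta_{k_0}\|^2\ge2/q .
\end{equation}
For large $q$ this forces $k_0\in X$.

There are at most $q^C$ labels $(l,j,j',X,k_0)$. Fix one, and let $\mathcal B$ be the set of $V\in V_0+\operatorname{supp}\PP$ satisfying \eqref{B1} and \eqref{B2}. It remains to show that $\PP(\mathcal B)\le2\varrho$.

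\medskip
\emph{Step 4: splitting the cluster.} Let $V\in\mathcal B$, and regard $Y$ as the diagonal matrix with entries $Y(x_k)$. By Step 2 and \eqref{B2}, $PYP$ differs from the rank one operator $\langle P\delta_{k_0},\cdot\rangle P\delta_{k_0}$ by at most $e^{(-2\nu+o(1))q}$. The range of $P$ has dimension at least two. So the extreme eigenvalues of $PYP$ on this range differ by at least $1/q$.

We use the following standard bound \cite{LL}. Suppose that the diagonal blocks of a Hermitian $2\times2$ block matrix have spectra at distance $a>0$, and that its off-diagonal block has norm $b$. Then deleting the off-diagonal blocks moves each ordered eigenvalue by at most $b^2/a$.

Apply this to the potential $V+tY$, with blocks given by $P$ and $1-P$. For $\varrho^9\le|t|\le\varrho^8$, the perturbed eigenvalues satisfy
\[
E_{j'}-E_j\ge\frac{|t|}q-2\varrho^{10}-\frac{e^{o(q)}t^2}{\varrho}>2\varrho^{10}.
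\]
Hence $V+tY\notin\mathcal B$. It follows that the sets $\mathcal B+i\varrho^9Y$, for integers $0\le i\le1/\varrho$, are pairwise disjoint.

These translations affect only the coordinates $a_k,b_k$ in \eqref{W} with $k<q$. They move each coordinate by at most
\[
2\varrho^8e^{\rho|X|}\|Y\|_\infty\le c_0q^{-2}.
\]
Fix the coordinates with $k\ge q$. The corresponding slice of $\mathcal B$ lies in a cube of dimension at most $2q$. It has at least $1/\varrho$ disjoint translates inside the dilation of that cube by $1+q^{-2}$. The dilated cube has at most twice the volume of the original one. Therefore $\PP(\mathcal B)\le2\varrho\le2e^{-\tau_0q}$, which proves \eqref{minami}. \qed

\section{Optimality}\label{secEx}

\subsection{The first term in Theorem \ref{thmC}}

Given $0<\Lambda<\beta$, take the almost Mathieu operator with $\lambda=e^\Lambda$ and an $\alpha$-Diophantine phase. Let $\alpha$ have partial quotients $a_{n+1}=\lceil4\pi\lambda e^{\beta q_n}\rceil$. Then $\beta(\alpha)=\beta$, and \eqref{ap} holds for every $\epsilon$. By Corollary \ref{corAMO}, $s=d=1-\Lambda/\beta$ holds $\mu$-a.e.

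\subsection{The second term in Theorem \ref{thmC}}

Fix $\lambda,\xi>0$ and let $X_1=\{0\}$. Given $X_n$, put $R_n=\max X_n$, choose an integer $q_n\ge10n(R_n+1)$, and define
\[
N_n=\lceil e^{\xi q_n}\rceil+2,\qquad X_{n+1}=X_n+q_n\{-N_n,\dots,N_n\}.
\]
Let $X=\bigcup_nX_n$ and $V=\lambda\chi_X$. For each $n$, the set $X$ is a union of translates of $X_n$ whose centers are at least $q_n$ apart. The potential is exactly $q_n$-periodic on $[-N_nq_n,N_nq_n]$. So it is $\beta$-almost periodic with parameter $\xi/\beta$, for every $\beta$.

The set $X$ has uniform density zero. Hence $\Lambda(E)$ is given by $E=2\cosh\Lambda(E)$ for $E>2$. If $\lambda$ is chosen suitably and $q_1$ is large, $\sigma(H)$ meets any prescribed open interval in $(2,\infty)$. We claim that
\begin{equation}\label{hier}
s(E)=d(E)=\frac{\xi}{\xi+\Lambda(E)}\qquad\text{for $\mu$-a.e.\ }E>2 .
\end{equation}
The lower bound is \eqref{low}, with $\beta$ large.

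For the upper bound, let $H_0$ be the free operator, and consider on $\ell^2(X)$ the operator
\[
K_X(E)=\lambda\chi_X(E-H_0)^{-1}\chi_X,\qquad K_X(E)(k,l)=\frac{\lambda e^{-\Lambda(E)|k-l|}}{2\sinh\Lambda(E)} .
\]
By the Birman--Schwinger principle, $E>2$ lies in $\sigma(H)$ if and only if $1\in\sigma(K_X(E))$. Fix a compact interval $J\subset(2,\infty)$ and $0<\Lambda_1<\min_J\Lambda$. For $E\in J$, the Schur test shows that $K_X(E)$ is within $Ce^{-\Lambda(E)(q_n-2R_n)}$ of a direct sum of copies of $K_{X_n}(E)$.

The eigenvalues of $K_{X_n}(E)$ decrease in $E$ at rate at least $\lambda(E+2)^{-2}$. So the set $Z_n$ of energies $E>2$ at which one of them equals $1$ has at most $|X_n|$ points. For large $n$, the set $\sigma(H)\cap J$ lies within $e^{-\Lambda_1q_n}$ of $Z_n$.

Let $e^{-\Lambda_1q_{n+1}}\le\eps<e^{-\Lambda_1q_n}$, and write $\eps=e^{-xq_n}$. We have $|Z_n|\le q_n$ and $|Z_{n+1}|\le(2N_n+1)q_n$. Using either $Z_n$ or $Z_{n+1}$, we cover $\sigma(H)\cap J$ by at most
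\[
Cq_ne^{\min\{x-\Lambda_1,\xi\}q_n}\le\eps^{-\xi/(\xi+\Lambda_1)-o(1)}
\]
intervals of length $\eps$. Thus $\sigma(H)\cap J$ has upper box dimension at most $\xi/(\xi+\Lambda_1)$. The same number bounds $d(E)$ for $\mu$-a.e.\ $E\in J$. Taking short intervals $J$ proves \eqref{hier}.

\subsection{The upper bound in Theorem \ref{thmAll}}

Let $V(x)=2\lambda\cos2\pi\omega x$ with $\lambda>1$ and an integer $\omega\ge1$. The operator is the almost Mathieu operator with frequency $\omega\alpha$ and phase $\omega\theta$. On its spectrum $L=\log\lambda$, and the acceleration with respect to $\theta$ is $\omega$ \cite{A}.

The cases $\beta=0$ and $\beta=\infty$ are trivial. Given $0<\beta<\infty$, define the partial quotients of $\alpha$ as follows. For odd $n$, choose $a_n\in\{1,\dots,\omega\}$ so that $\omega$ divides $q_n$, and put $a_{n+1}=\lceil e^{\beta q_n}\rceil$. This is possible because $q_{n-1}$ is coprime to $\omega$, by induction. Then $\beta(\alpha)=\beta$.

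Recall that $\beta(\alpha)=\limsup_{k\to\infty}-k^{-1}\log\|k\alpha\|_{\R/\Z}$. This formula gives $\beta(\omega\alpha)\le\omega\beta$, and the choice $k=q_n/\omega$ gives equality. By Corollary \ref{corAMO}, for a.e.\ $\theta$ we have $s=d=D_\omega$ $\mu$-a.e.

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lemT}}

For $|x-\theta|\le r/2$, the Taylor polynomial of degree $m$ differs from $f(x)$ by at most $CB|x-\theta|^{m+1}$. This gives part 1. By Lagrange interpolation, for $h\le1$ the Taylor polynomial has modulus at least $c'ah^m$ at one of the given points, where $c'=c'(m)$. The remainder is at most half of this if $h\le ca/B$ with $c$ small. Since $a\le CB$ by Cauchy's estimate, a small $c$ also ensures $h\le\min\{1,r/2\}$. \qed

\subsection{Proof of Lemma \ref{lemJL}}

Let $u_0,u_1$ be the solutions with $u_i(j)=\delta_{ij}$ for $i,j\in\{0,1\}$. Let $\lambda_-\le\lambda_+$ be the eigenvalues of their Gram matrix on $[0,\ell]$. Then $a\le\lambda_-\le\lambda_+\le b$. Put $K(k,l)=u_1(k)u_0(l)-u_0(k)u_1(l)$. By Lagrange's identity,
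\[
\sum_{0\le l<k\le\ell}K(k,l)^2=\lambda_-\lambda_+ .
\]
Fix $j\in\{0,1\}$. Let $\psi=\chi_{I(E,r)}(H)\delta_j$ and $f=(H-E)\psi$, so that $\|f\|\le r\|\psi\|$. Let $u$ be the solution that agrees with $\psi$ at $0$ and $1$. Variation of parameters gives
\[
\psi(k)=u(k)+\sum_{l=1}^{k-1}K(k,l)f(l),\qquad k\ge0 .
\]
Therefore
\[
\lambda_-\psi(j)^2\le\sum_{k=0}^\ell u(k)^2\le\big(1+r\sqrt{\lambda_-\lambda_+}\big)^2\|\psi\|^2 .
\]
Since $\psi(j)=\|\psi\|^2=\mu_j(I(E,r))$, we obtain $\mu_j(I(E,r))\le2/\lambda_-+2r^2\lambda_+$. Add the two values of $j$. \qed

\end{document}
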